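# Menger's compactification problem in codimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $m-n\ge 3$, then every $n$-dimensional subset of $\mathbb R^m$ embeds in an $n$-dimensional compact subset of $\mathbb R^m$. In this range the Nöbeling space $N^m_n$ and the Menger compactum $M^m_n$ are therefore universal for all $n$-dimensional subsets of $\mathbb R^m$. The main step extends Štan'ko's re-embedding theorem from compacta to arbitrary sets. Menger's problem of 1929 now remains open only in codimension two.

## 1. Introduction

Let $N^m_n$ be the $n$-dimensional space of points of $\mathbb R^m$ with at most $n$ rational coordinates. Let $M^m_n$ be the $n$-dimensional Menger compactum in $\mathbb R^m$.

In the stable range $m\ge 2n+1$ these spaces, and the pseudo-boundaries of $\mathbb R^m$, are well understood. For instance, Chigogidze and Zarichnyi [CZ] characterize the pseudo-boundary $\sigma_n^{2n+1}$, starting from an embedding into a Nöbeling space. For $m\le 2n$ even the basic embedding questions have remained open.

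1. (Menger [Me].) Does every $n$-dimensional subset of $\mathbb R^m$ embed in an $n$-dimensional compact subset of $\mathbb R^m$? This asks whether dimension satisfies Menger's axioms on the subsets of $\mathbb R^m$; see [HW, Na].
2. (Chigogidze's conjecture [Ch].) Does every $n$-dimensional subset of $\mathbb R^m$ embed in $N^m_n$?
3. (Engelking [En].) Does $N^m_n$ have an $n$-dimensional compactification that embeds in $\mathbb R^m$?

**Previous results.** The answers are classically positive when $m\ge 2n+1$ (Menger, Nöbeling, Hurewicz) and when $m-n\le1$ (going back to Sierpiński); see [En]. Štan'ko [S1, S2] proved that every *compact* $n$-dimensional subset of $\mathbb R^m$ embeds in $M^m_n$. Nagórko [Na] answered Question 3 for $m-n=2$, by treating subsets that satisfy a tameness condition. To my knowledge, Questions 1 and 2 were open for every pair with $n+2\le m\le 2n$, and Question 3 for every pair with $n+3\le m\le 2n$.

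**Theorem 1.** *If $m-n\ge3$, every subset of $\mathbb R^m$ of dimension at most $n$ embeds in a compact subset of $N^m_n$.*

This follows from an approximation theorem. Write $\mathcal H^s$ for Hausdorff measure.

**Theorem 2.** *Let $n+3\le m\le 2n$, and let $X\subset\mathbb R^m$ be any set with $\dim X\le n$. Let $\Sigma\subset \mathbb R^m$ be $\sigma$-compact with $\mathcal H^{m-n}(\Sigma)=0$. For every continuous $\varepsilon:X\to(0,\infty)$ there is an embedding $f:X\to\mathbb R^m\setminus\Sigma$ with $|f(x)-x|<\varepsilon(x)$.*

**Corollary 3.**

- (a) *If $m-n\ge3$, every $n$-dimensional subset of $\mathbb R^m$ embeds in $N^m_n$ and in $M^m_n$.*
- (b) *Question 3 has a positive answer for all $m$ and $n$.*
- (c) *For all $m$ and $n$, every $n$-dimensional subset of $\mathbb R^m$ has an $n$-dimensional compactification in $\mathbb R^{m+1}$.*

Part (a) combines Theorem 1 with Štan'ko's theorem. Part (b) adds Nagórko's theorem and the classical cases. For (c), the case $m-n\le1$ is classical, and otherwise Theorem 1 applies in $\mathbb R^{m+1}$.

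I do not settle Questions 1 and 2 for $n=m-2$, $m\ge4$. The proof creates two-dimensional exceptional sets, which a set of codimension two cannot in general avoid.

**Outline.** Without compactness, the main difficulty is to move $X$ off an arc. The complement of $X$ need not contain arcs. It contains only continua whose neighbourhoods carry paths that agree up to commutators.

In §§3–5 we cancel these commutators by surgeries on circles. The resulting maps are not injective, but they can be approximated by embeddings defined off two-dimensional sets. In §6 we treat cells of dimension at least two. In §7 an iteration removes the exceptional sets and produces a true embedding.

Passing a set through itself along thin discs is an idea of Štan'ko [S2]. Section 4 is a version of Bing's shrinking argument [Bi] and of Edwards's spun form of it [Ed]. The final step uses Nagórko's push-away move [Na].

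## 2. Preliminaries

All spaces are separable and metrizable. We use the following standard facts. For (F1)–(F4) see [En, HW].

- **(F1)** The countable closed sum theorem holds, and $\dim(A\cup B)\le\dim A+\dim B+1$.
- **(F2)** If $\mathcal H^{j+1}(A)=0$, then $\dim A\le j$.
- **(F3)** If $C$ is closed in $Z$ and $\dim(Z\setminus C)\le n$, every map $C\to S^n$ extends over $Z$.
- **(F4)** (Mazurkiewicz.) If $V\subset\mathbb R^m$ is open and connected and $\dim X\le m-2$, any two points of $V\setminus X$ lie in a continuum in $V\setminus X$.
- **(F5)** The Čech cohomology of any subset of a metric space is the direct limit of the cohomology of its open neighbourhoods [Sp].
- **(F6)** If $m\ge2j+2$, homotopic PL embeddings of $S^j$ in an $m$-manifold are ambient isotopic with compact support [Hu]. The same holds for smooth arcs relative to their ends when $m\ge4$.

A set is *$j$-thin* if its $\mathcal H^{j+1}$-measure is zero. *Thin* means $2$-thin.

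Maps are *arbitrarily small* if they can be chosen to move points less than any prescribed positive continuous function. A control function on $X$ is bounded below by one defined on a neighbourhood of $X$, by a partition of unity. A composite of boundedly many sufficiently small maps is small.

**Lemma 2.1.**

(a) *Let $Q$ be a subcomplex of a triangulated manifold $U$. Let $\Gamma$ be the union of the simplices of the barycentric subdivision that miss $Q$. Then $U\setminus\Gamma$ has a locally bi-Lipschitz embedding into any neighbourhood of $Q$, fixing $Q$ and preserving simplices.*

(b) *Let $U\subset\mathbb R^m$ be open, and let $\Sigma$ be closed in $U$ and $j$-thin. For any control function there are a closed $j$-polyhedron $P\subset U$ and a correspondingly small locally bi-Lipschitz embedding $U\setminus P\to U\setminus\Sigma$.*

*Proof.* (a) Write points as $(1-s)q+sp$ with $q\in Q$, $p\in\Gamma$ and $s<1$. Replace $s$ by $\lambda(q)s$, where $\lambda>0$ is small and locally Lipschitz.

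(b) The projection of $\Sigma$ to any $(j+1)$-plane has measure zero. After a generic translation of coordinates, $\Sigma$ therefore misses every rational $(m-j-1)$-plane. Apply (a) to the $(m-j-1)$-skeleton of a fine triangulation of $U$ with rational vertices. ∎

A *$j$-tube* is a set $T=\tau(\mathbb R^j\times D^{m-j})$, where $\tau$ is a smooth embedding of $\mathbb R^j\times\mathbb R^{m-j}$. Its *core* is $\tau(\mathbb R^j\times0)$, and $T^*$ is $T$ minus its core. The *meridians* of $T$ are the maps $\omega\mapsto\tau(x,r\omega)$ of $S^{m-j-1}$, for $0<r\le1$.

A *tube system* in an open set $O$ is a locally finite family of disjoint tubes, each closed in $O$. We write $O^*$ for $O$ minus the cores. If $P$ is a finely triangulated closed $j$-polyhedron in $U$, its open $j$-simplices are the cores of a system of small tubes in $U\setminus P^{(j-1)}$.

From now on $m\ge6$. In §§3–5 we put $k=m-2$.

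## 3. Almost embeddings and a surgery move

An *almost embedding* $e:O\dashrightarrow M$ between open subsets of $\mathbb R^m$ is an embedding $O\setminus\Sigma\to M$, with $\Sigma$ thin and closed in $O$, under which preimages of thin sets are thin. It is an open map with dense domain. We write $e(V)$ for $e(V\setminus\Sigma)$. Composites of almost embeddings are almost embeddings.

Let $O$ be open and $g:O\to\mathbb R^m$ continuous.

- Let $M$ be open, with a continuous pseudometric $d$. An *$(M,d)$-approximation* of $g$ is an almost embedding $e:g^{-1}(M)\dashrightarrow M$ with $d(e,g)\le1$ pointwise. The map $g$ is *approximable* if it has one for every $(M,d)$.
- A value of $g$ is *good* if $g$ is a homeomorphism over some neighbourhood of it in $\mathbb R^m$. The map $g$ is *neat* if it takes thin sets to thin sets and its values that are not good form a thin set.

**Lemma 3.1.** *Let $g_t:O_{t+1}\to O_t$, $t\ge0$, be maps of open sets, and put $G_t=g_0\cdots g_{t-1}$. Given $(M,d)$, put $M_t=G_t^{-1}(M)$. Let $e_t:M_{t+1}\dashrightarrow M_t$ satisfy $d(G_te_t,G_tg_t)\le2^{-t-1}$.*

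*Suppose that, outside a thin set, each point of an open set $O$ has a neighbourhood $V$ such that, for all large $t$, we have $V\subset M_t$ and $e_t=g_t=\mathrm{id}$ on $V$. Then $e=\lim e_0\cdots e_t$ defines an almost embedding $O\dashrightarrow M$, and $d(e,\lim G_t)\le1$.*

*Proof.* The sets $V$ cover an open subset of $O$ with thin complement. On any two of them, $e$ is given by one finite composite of almost embeddings. So $e$ is an almost embedding. The estimate follows by telescoping. ∎

Write $\mathbb R^m=\mathbb R^2\times\mathbb R^k$ with coordinates $(w,y)$. Put $\Delta=\{|w|\le2,\ y=0\}$ and $c=\partial\Delta$. The closed $1$-neighbourhood $L$ of $c$ consists of the points
$$[u,r,\omega]=\big((2+r\omega_0)u,\ r\omega'\big),\qquad u\in S^1,\quad 0\le r\le1,\quad \omega=(\omega_0,\omega')\in S^k .$$
Fix $u_0\in S^1$. Let $B$ be the disc $\{[u_0,r,\omega]:r\le 3/4\}$, and let $S=\partial B$.

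**Lemma 3.2.** *There are a map $\theta:\mathbb R^m\setminus c\to\mathbb R^m$ and an embedding $\vartheta:\mathbb R^m\setminus(c\cup S)\to\mathbb R^m\setminus c$, with $\theta\vartheta=\mathrm{id}$, such that:*

1. *Both are the identity outside $L$, and $\theta(L\setminus c)\subset L\cup\Delta$.*
2. *The map $\theta$ is a diffeomorphism over $\mathbb R^m\setminus(\Delta\cup S)$, and all its other values lie in $\Delta$.*
3. *The map $\vartheta$ takes a parallel of $c$ close to $c$ to a loop that is null-homotopic in $L$.*
4. *The map $\theta$ is injective near $c$, and $\theta[u,r,\omega]\to[u_0,3/4,\omega]$ uniformly as $r\to0$.*
5. *The map $\theta$ is approximable. For any neighbourhood $V$ of $\Delta$, the approximations can be chosen to equal $\theta$ off $\theta^{-1}(V)$ and to map $\theta^{-1}(V)$ into $V$.*

*Proof.* Identify $L\setminus c$ with $(D^2\setminus0)\times S^k$ by $[u,r,\omega]\leftrightarrow(ru,\omega)$. Adding $0\times S^k$ to $\mathbb R^m\setminus c$ gives the manifold $Z$ obtained by surgery on $c$. Put $Z_0=\frac12D^2\times S^k$ and $\omega_*=(-1,0)$.

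Choose a diffeomorphism $\kappa:[\frac12,1]\to[0,1]$ with $\kappa(r)=r$ for $r\ge\frac23$. In the stereographic coordinate $v$ on $S^k\setminus\omega_*$, put
$$A_r(v)=a(r)v+(1-a(r))\frac{v}{\sqrt{1+|v|^2}} .$$
Here $a:[\frac12,1]\to[0,1]$ is smooth, vanishes only at $\frac12$, and equals $1$ for $r\ge\frac23$. For $r>\frac12$, $A_r$ is a homeomorphism of $S^k$ fixing $\omega_*$. The map $A_{1/2}$ takes $S^k\setminus\omega_*$ diffeomorphically onto the hemisphere $\omega_0>0$.

Define a continuous map $\sigma:Z\to\mathbb R^m$ to be the identity outside $L$, and
$$\sigma(ru,\omega)=\begin{cases}[u,\kappa(r),A_r\omega],&r>1/2,\\ (4ru,0),&r\le1/2.\end{cases}$$
It maps $Z\setminus Z_0$ homeomorphically onto $\mathbb R^m\setminus c$, and it maps $Z_0$ onto $\Delta$.

Take a diffeomorphism of $D^2$ that is the identity near the boundary and sends $0$ to $\frac34u_0$. Let $\Phi$ be the induced diffeomorphism of $Z$. Put
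$$\theta=\sigma\Phi|_{\mathbb R^m\setminus c},\qquad \vartheta=\Phi^{-1}(\sigma|_{Z\setminus Z_0})^{-1}.$$
Properties 1, 2 and 4 are immediate. Property 3 holds because a circle of radius slightly more than $\frac12$ bounds a disc in $D^2\setminus\{\frac34u_0\}$.

For property 5 it suffices to approximate $\sigma$. The exceptional set will be the $2$-sphere $\Sigma_0=(\Delta\setminus L)\cup(D^2\times\omega_*)$. For $z\in Z\setminus\Sigma_0$ write $\sigma(z)=(w,y)$, and put
$$\Xi(z)=\frac{y}{\operatorname{dist}(\sigma(z),\Delta)}\quad(z\notin Z_0),\qquad \Xi(ru,\omega)=(A_{1/2}\omega)'\quad(r\le\tfrac12).$$
This function is continuous, because just outside $Z_0$ it equals $(A_r\omega)'$.

Take $V$ open. Choose a smooth $\lambda\ge0$ on $\mathbb R^2$ that is positive exactly where $(w,0)\in M\cap V$. Make it so small that, for these $w$, the disc $\{w\}\times2\lambda(w)D^k$ lies in $M\cap V$ and has $d$-diameter at most $1$. On $\sigma^{-1}(M)\setminus\Sigma_0$ set
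$$e(z)=\Big(w,\ y+\max\{0,\lambda(w)-|y|/2\}\,\Xi(z)\Big).$$
This differs from $\sigma$ only within those discs.

Off $Z_0$, the passage from $\sigma(z)$ to $e(z)$ preserves $w$ and the direction of $y$. It replaces $|y|$ by a function of $|y|$ with slope at least $\frac12$. When $|w|\le2$, the new value exceeds $\lambda(w)$. On $Z_0$, the map $e$ is a smooth embedding into $\{|w|\le2,\ |y|<\lambda(w)\}$. Hence $e$ is injective, and it is an embedding by invariance of domain. Its inverse is locally Lipschitz on each of the two pieces, so preimages of thin sets are thin. ∎

## 4. Folding spheres

Let $\mathcal G_k$ be the group of diffeomorphisms of $S^k$ that are smoothly isotopic to orthogonal maps. Define the *folds*
$$\phi_\pm(x_0,x_1,\dots,x_k)=(\pm|x_0|,x_1,\dots,x_k).$$
Let $\mathcal R_0(\delta)$ be the set of maps $S^k\to\mathbb R^m$ whose image has diameter less than $\delta$. Let $\mathcal R_{r+1}(\delta)$ consist of the maps $\psi$ for which some $h\in\mathcal G_k$ puts both $\psi h\phi_+$ and $\psi h\phi_-$ in $\mathcal R_r(\delta)$. These sets are open in the uniform topology and increase with $r$.

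**Lemma 4.1.** *Every map $S^k\to\mathbb R^m$ lies in $\mathcal R_r(\delta)$ for some $r$.*

*Proof.* A *folding family* is obtained from $\{\mathrm{id}\}$ by finitely many replacements of a member $\beta$ by the pair $\beta h\phi_+$, $\beta h\phi_-$. Here we allow $h$ in the uniform closure of $\mathcal G_k$. By openness, it suffices to find folding families whose members all have arbitrarily small images. We do this for every $k\ge0$.

*Making the last coordinate small.* Work first on $D^2$, with coordinates $(x_0,s)$ and the same folds. Call closed sets $F_1,\dots,F_l$ *stacked* if there are disjoint proper arcs $J_1,\dots,J_{l-1}$, missing these sets, that cut the disc into consecutive regions with $F_i$ in the $i$-th region.

For $l\ge2$, choose a proper arc $E$ crossing each $J_i$ once. In the first region let $E$ run close to $J_1$ to the right-hand boundary. In the last region let it run close to $J_{l-1}$ to the left-hand boundary. Then one side of $E$ misses $F_1$, and the other side misses $F_l$.

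Let $h$ be a diffeomorphism taking the diameter $x_0=0$ to $E$. Under each of $h\phi_\pm$, one of $F_1,F_l$ has empty preimage. The preimages of the other $l-1$ sets are stacked, as the doubled halves of the arcs show.

After $l-1$ rounds, the image of each member meets at most one $F_i$. Take the $F_i$ to be closely spaced horizontal chords. The images are connected, so $s$ varies little on each.

For $k\ge1$, project $S^k$ to $D^2$ by $(x_0,x_k)$. A diffeomorphism $h$ of $D^2$ lifts to
$$\big(v,\sqrt{1-|v|^2}\,\xi\big)\mapsto\big(h(v),\sqrt{1-|h(v)|^2}\,\xi\big);$$
for $k=1$ we simply restrict $h$ to the boundary. The lift lies in $\mathcal G_k$, since $h$ is isotopic to an orthogonal map. So there are folding families $\{\beta'\}$ on $S^k$ for which each $x_k\circ\beta'$ has small range.

*Induction on $k$.* On $S^0$ the folds are constant. Let $\{\beta\}$ be a family on $S^{k-1}$ with small images. The suspensions $\Sigma\beta$ form a folding family on $S^k$: the suspension of an element of $\mathcal G_{k-1}$ is approximated in $\mathcal G_k$ by using its isotopy near the poles. The composites $(\Sigma\beta)\beta'$ form a folding family with small images. ∎

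The next lemma describes the spun Bing double.

**Lemma 4.2.** *Let $\mathbb B\subset\mathbb R\times\mathbb R^{k+1}$ be the closed ball of radius $2$ about the origin. Let $P=\mathbb R\times0$, $\mu(\omega)=(0,\omega)$ and $h\in\mathcal G_k$. There are disjoint smooth embeddings $b_\pm:D^{k+1}\to\operatorname{int}\mathbb B$ such that:*

- *the maps $b_\pm|_{S^k}$ miss $P$ and are as close as we wish to $\mu h\phi_\pm$;*
- *the arc $P\cap\mathbb B$, closed up in $\partial\mathbb B$, represents the commutator of a basis of the rank two free group $\pi_1\big(\mathbb B\setminus(b_+S^k\cup b_-S^k)\big)$.*

*Proof.* First let $h=\mathrm{id}$. Use coordinates $(x,y_0,y')$ and pass to the half-space with coordinates $(x,y_0,|y'|)$. The meridian $\mu$ becomes a semicircle. Take two thin hairpin arcs, each starting and ending on the boundary plane near one end of the semicircle. Let them follow the semicircle to its top and clasp there, with two crossings.

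This is a trivial tangle: moving the endpoints in the plane undoes the clasp. So the arcs bound disjoint half-discs. Spinning these in the variable $y'$ gives $b_\pm$, with boundaries close to $\mu\phi_\pm$.

Spinning preserves the fundamental group of the complement, by van Kampen's theorem. By the Wirtinger presentation, this group is free on the meridians $\xi,\eta$ of the two overpasses. The closed-up axis encircles the two ends of one hairpin. With suitable orientations it therefore represents a conjugate of $\xi(\eta\xi\eta^{-1})^{-1}=[\xi,\eta]$.

For general $h$, apply the diffeomorphism $(x,r\omega)\mapsto(x,rh_r(\omega))$, where $h_r$ is a fixed orthogonal map for small $r$ and $h_r=h$ for $r\ge\frac12$. ∎

## 5. Moving a set off a graph

**Lemma 5.1.** *Let $X\subset\mathbb R^m$ have dimension at most $m-2$, and let $p,q$ be distinct points outside $X$. There is a continuum $K\subset\mathbb R^m\setminus X$ containing $p$ and $q$ whose open neighbourhoods $N$ carry classes $z_N\in H_1(N,\{p,q\})$, compatible under inclusion, with $\partial z_N=q-p$.*

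*Proof.* The set $X\cup\{\infty\}\subset S^m$ has dimension at most $m-2$. So a generator of $H^{m-1}(S^m\setminus\{p,q\})$ vanishes on it. By (F5), the generator vanishes on $S^m\setminus K$ for some compact $K\subset\mathbb R^m\setminus X$ containing $p,q$.

We may enlarge $K$ to a continuum. Take finite $2^{-i}$-nets in $K$. Using (F4), join the points of the first net to each other, and join each point of each later net to a nearby point of the preceding one. Use continua that miss $X$ and whose diameters tend to zero.

Lift the generator to $H^{m-1}(S^m\setminus\{p,q\},\,S^m\setminus K)$. Restrict the lift to the compact pair $(S^m\setminus W,\,S^m\setminus N)$, where $W$ consists of two small open balls about $p$ and $q$. Alexander duality gives the required class in $H_1(N,W)=H_1(N,\{p,q\})$. ∎

The next proposition replaces one arc by many, with control on their meridians.

**Proposition 5.2.** *Let $T=\mathbb R\times D^{k+1}\subset\mathbb R^m$, with core $P$. Let $X\subset T$ have dimension at most $m-2$. For each meridian $\mu$ in $\operatorname{int}T$, let there be given $h_\mu\in\mathcal G_k$ and open neighbourhoods $\mathcal N_\mu^\pm$ of $\mu h_\mu\phi_\pm$ in $C(S^k,\operatorname{int}T^*)$.*

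*Then there are an open set $O\supset X\cup(\mathbb R^m\setminus\operatorname{int}T)$, a system of $1$-tubes $T_i\subset\operatorname{int}T$ in $O$, and a neat approximable map $g:O^*\to\mathbb R^m\setminus P$ such that:*

- (a) *the map $g$ and its approximations are the identity near $\mathbb R^m\setminus\operatorname{int}T$, and send points of $\operatorname{int}T$ into $\operatorname{int}T$;*
- (b) *the map $g$ is injective on $\bigcup T_i^*$, and each $g(T_i^*)$ has compact closure in $\operatorname{int}T^*$;*
- (c) *for each $i$, one of the sets $\mathcal N^\pm_\mu$ contains $g\mu'$ for all meridians $\mu'$ of $T_i$.*

*Proof.* **Step 1: preparation.** Let $P_\infty$ be the union of the two rays $|x|\ge1$ in $P$. Choose a smooth $\lambda\ge0$ on $\mathbb R^{k+1}$, supported in $|y|\le\frac12$, with $\lambda(0)=1$. The smooth embedding
$$(x,y)\mapsto\Big(x\big/\sqrt{1+\lambda(y)x^2},\ y\Big)$$
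has open image $\Omega$ missing $P_\infty$. Replace $X$ by its image. We shall construct everything with $O\subset\Omega$, and pull it back at the end.

Apply Lemma 5.1 in $\operatorname{int}T\cong\mathbb R^m$ to the endpoints $p,q$ of the rays. Let $D\subset\operatorname{int}T$ be a compact convex polytope whose interior $N_0$ contains $K$. Choose connected open neighbourhoods $N_0\supset N_1\supset\cdots$ shrinking to $K$. Represent $z_{N_t}$ by a path $\gamma_t$ in $N_t$ from $p$ to $q$, with $\gamma_0$ straight.

The loop $\gamma_{t+1}\gamma_t^{-1}$ is a product of commutators in $\pi_1(N_t,p)$. By repeating each $N_t$ finitely often and inserting intermediate paths, we arrange that
$$\gamma_{t+1}\simeq[\alpha_t,\beta_t]\,\gamma_t\quad\text{in }N_t,\qquad\alpha_t,\beta_t\in\pi_1(N_t,p).\tag{1}$$

Triangulate $D\setminus K$, and let $\Pi$ be the $2$-skeleton. Let $D_t$ be the union of $K$, $\Pi$ and all simplices that meet $N_t$. The polytope $D$ is obtained from $D_t$ by attaching finitely many cells of dimension at least three, so $D_t$ is simply connected. Choose decreasing open neighbourhoods $V_t$ of $D_t$, with compact closures in $\operatorname{int}T$, such that
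$$\bigcap_t\overline V_t=K\cup\Pi.\tag{2}$$
Every loop in $N_t$ is null-homotopic in $V_t$.

**Step 2: cancelling one commutator.** We construct finite unions of circles $\emptyset=C_0\subset C_1\subset\cdots$ and maps
$$G_t=g_0\cdots g_{t-1}:\mathbb R^m\setminus C_t\to\mathbb R^m,\qquad G_0=\mathrm{id}.$$
The map $G_t$ will be a diffeomorphism over a neighbourhood of $P$. The preimage $G_t^{-1}(P)$ will be the smooth line $\ell_t=P_\infty\cup\gamma_t$, where $\gamma_t$ may be changed within its homotopy class in $N_t$.

Suppose $G_t$ is given. Choose a small round ball $\mathbb B\subset\operatorname{int}T$, centred on $P$, over which $G_t$ is a diffeomorphism, with $\mathbb B'=G_t^{-1}(\mathbb B)\subset N_t\setminus P_\infty$. Apply a rescaled Lemma 4.2 in $\mathbb B$, obtaining discs whose boundary maps lie in $\mathcal N_\mu^\pm$. Fix disjoint compact neighbourhoods $Y_t^\pm\subset\operatorname{int}\mathbb B\setminus P$ of the boundary spheres. By taking $\mathbb B$ small we ensure that it misses all earlier $Y_s^\pm$.

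Let $B_\pm\subset\mathbb B'$ be the pulled-back discs, and $S_\pm$ their boundaries. Then
$$\pi_1\big(N_t\setminus(S_+\cup S_-),p\big)=\pi_1(N_t,p)*\mathbb F .$$
The first factor is represented by loops missing the discs. The second is $\pi_1(\mathbb B'\setminus(S_+\cup S_-))$, joined to $p$ along $\gamma_t$. It is free on loops $\xi_\pm$ dual to $B_\pm$.

In this complement $\gamma_t\simeq w\gamma_t'$, where $\gamma_t'$ is rerouted along $\partial\mathbb B'$ and $w$ is the commutator of a basis of $\mathbb F$. Hence there is a homomorphism $\rho:\mathbb F\to\pi_1(N_t,p)$ with $\rho(w)=[\alpha_t,\beta_t]$.

Choose disjoint smooth circles $c_\pm\subset N_t\setminus(C_t\cup\ell_t)$ representing $\xi_\pm\rho(\xi_\pm)^{-1}$. Each is to meet $B_+\cup B_-$ only once, transversally, at the centre of its own disc. By general position they bound disjoint embedded $2$-discs in $V_t\setminus(C_t\cup P_\infty)$.

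Tubular neighbourhoods of these $2$-discs give two disjoint copies of a neighbourhood of $L\cup\Delta$ from Lemma 3.2. We can choose them so that $c$ becomes $c_\pm$, the copies of $L$ lie in $N_t$, and $B$ becomes a small concentric subdisc of $B_\pm$, with its parametrization. (Reflect $\mathbb R^k$ if necessary to match orientations.) An ambient isotopy supported near $B_+\cup B_-$ and fixing the circles expands these subdiscs to $B_\pm$.

Finally, perturb the two copies slightly so that the discs $\Delta_t^\pm$ corresponding to $\Delta$ miss $\ell_t$, and so that each $c_\pm$ contains a point outside $X$. Mark these two points. All earlier conditions persist.

Let $\theta_t$ and $\vartheta_t$ be given by Lemma 3.2 in these two copies, and by the identity elsewhere. Then $\theta_t^{-1}(\ell_t)$ is the smooth line $P_\infty\cup\vartheta_t(\gamma_t)$. Removing circles does not change fundamental groups, so $\vartheta_t$ induces a homomorphism
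$$\pi_1(N_t,p)*\mathbb F\to\pi_1(N_t,p).$$
Paths that miss $B_\pm$ can be pushed radially out of the copies of $L$. So this homomorphism is the identity on the first factor, and $\gamma_t'$ keeps its class. By Lemma 3.2(3) it kills $c_\pm$, so it equals $\rho$ on $\mathbb F$. Thus (1) gives
$$\vartheta_t(\gamma_t)\simeq[\alpha_t,\beta_t]\gamma_t\simeq\gamma_{t+1}\quad\text{in }N_t .$$

Put $C_{t+1}=C_t\cup c_+\cup c_-$. Make $\ell_{t+1}$ a smooth embedded line missing $C_{t+1}$. By (F6), some diffeomorphism $H_t$ with compact support in $N_t\setminus C_{t+1}$ carries $\ell_{t+1}$ to $\theta_t^{-1}(\ell_t)$. Set $g_t=\theta_tH_t$. This map is the identity outside $N_t$ and sends points of $V_t$ into $V_t$.

**Step 3: the limit.** The circles form a locally finite family away from $K$. Let $O$ be $\Omega$ minus $K$ and the marked points. On $O\setminus\bigcup C_t$ the sequence $G_t$ is locally eventually constant. Its limit $g$ misses $P$, because $\ell_t\subset N_t\cup P_\infty$.

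The circles meet $O$ in a locally finite family of open arcs. Near each point of an arc created at stage $t$ we have $g=G_t\theta_t$. Take tubes about these arcs of the form $r\le\delta(u)$ in the coordinates $[u,r,\omega]$. If they are thin enough, Lemma 3.2(4) shows that $g$ maps them, minus their cores, injectively into $Y_t^\pm$, and that (c) holds. This also proves (b).

The map $g$ takes thin sets to thin sets. Let $y=g(z)$ lie outside the thin set $g(\Pi\cap O^*)\cup\bigcup_t G_t(\Delta_t^\pm)$. By Lemma 3.2(2), $y$ is a good value of every $G_t$. By (2), $z\notin\overline V_t$ for large $t$. All later factors fix the complement of $V_t$ and send $V_t$ into itself. So $y$ is a good value of $g$, and $g$ is neat.

Given $(M,d)$, Lemma 3.2(5) provides arbitrarily close approximations $e_t$ of $g_t$ that fix the complement of $V_t$ and send $V_t$ into itself. By (2), Lemma 3.1 applies on $g^{-1}(M)$, with thin set $\Pi$. So $g$ is approximable, and (a) holds. ∎

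Call a continuous map $g:X\to\mathbb R^m$ of a set $X\subset\mathbb R^m$ *flexible* if the following holds. For every open $M\supset g(X)$ and every open cover $\mathcal W$ of $M$, there are an open $O\supset X$ and an almost embedding $e:O\dashrightarrow M$ such that each $x\in X$ has a neighbourhood $V$ with $e(V)\cup\{g(x)\}$ contained in a member of $\mathcal W$.

**Proposition 5.3.** *Let $U\subset\mathbb R^m$ be open, let $\Gamma$ be closed in $U$ and $1$-thin, and let $X\subset U$ have dimension at most $m-3$. Then there are arbitrarily small flexible maps $g:X\to U\setminus\Gamma$ with $\dim g(X)\le m-3$.*

*Proof.* By Lemma 2.1 we may assume that $\Gamma$ is a finely triangulated graph. Since $X$ has empty interior, a small diffeomorphism moves it off the vertices. Let $\mathcal T_0$ be a system of small tubes about the edges in $O_0=U\setminus\Gamma^{(0)}$.

**Construction.** Apply Proposition 5.2 in every tube, then in every new tube, and so on. This gives open sets $O_l\supset X$, tube systems $\mathcal T_l$, and neat maps $g_l:O_{l+1}^*\to O_l^*$. Put $G_l=g_0\cdots g_{l-1}$.

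We choose the data $h_\mu,\mathcal N^\pm_\mu$ as follows. Each $T\in\mathcal T_l$ carries a label $(a,r)$ such that $G_l\mu\in\mathcal R_r(1/a)$ for all its meridians $\mu$. The value $r=\infty$ imposes no condition. Initial labels are $(1,\infty)$. Before treating a tube labelled $(a,0)$, we relabel it $(a+1,\infty)$.

By Lemma 4.1 and the definition of $\mathcal R_r$, each meridian $\mu$ admits a finite $r'<r$ and an $h_\mu$ with $G_l\mu h_\mu\phi_\pm\in\mathcal R_{r'}(1/a)$. Put
$$\mathcal N_\mu^\pm=\{\psi:\ G_l\psi\in\mathcal R_{r'}(1/a),\ \ \|G_l\psi-G_l\mu h_\mu\phi_\pm\|<1/a\}.$$
Label each new tube $(a,r')$, according to Proposition 5.2(c).

A tube $T\in\mathcal T_l$ labelled $(a,0)$ has $\operatorname{diam}G_l(T^*)\le3/a$. Along any infinite nested sequence of tubes $T_l\in\mathcal T_l$, the label $a$ tends to infinity. Hence the sets $G_l(T_l^*)$ have diameters tending to zero. Each has compact closure in the preceding one.

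Let $X_\infty$ be the set of points of $X$ that lie in tubes of every level. For $x\in X_\infty$, let $g(x)$ be the point common to the corresponding sets $G_l(T_l^*)$. For any other $x$, put $g(x)=G_l(x)$ with $l$ large. In all cases,
$$x\in T\in\mathcal T_l\quad\Longrightarrow\quad g(x)\in G_l(T^*).\tag{3}$$
Near a point outside $X_\infty$ we have $g=G_l$ for some $l$. A point of $X_\infty$ is interior to all its tubes. So $g$ is continuous. It is small and misses $\Gamma$.

**Dimension of the image.** By Proposition 5.2(b), the sets $G_l(\operatorname{int}T^*)$, $T\in\mathcal T_l$, are open and disjoint. Their traces, over all $l$, form a clopen base of $g(X_\infty)$. So $\dim g(X_\infty)\le0$.

Let $E_l$ be the set of values of $g_l$ that are not good. The set $E=\bigcup G_l(E_l)$ is thin. Suppose that $x\in X$ lies in no tube of level $l$ and that $g(x)\notin E$. Then $G_l$ is a homeomorphism over a neighbourhood $W$ of $g(x)$, and we may assume that $G_l^{-1}(W)$ misses the tubes of level $l$. By (3), $g(X)\cap W$ is homeomorphic to a subset of $X$.

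So $g(X)$ has a relatively open subset of dimension at most $m-3$ whose complement lies in $E\cup g(X_\infty)$. That complement has dimension at most $2+0+1\le m-3$. By (F1), $\dim g(X)\le m-3$.

**Flexibility.** Given $M$ and $\mathcal W$, choose a compatible metric $d$ on $M$ whose balls of radius $3$ refine $\mathcal W$. Call $T\in\mathcal T_l$ *finished* if $G_l(T^*)$ lies in $M$ and has $d$-diameter at most $1$. Each point of $X$ lies in only finitely many unfinished tubes.

Truncate the construction by using the identity on $T^*$ from the moment a finished tube $T$ is reached. Let $G'$ be the resulting limit map, defined where the composites are locally eventually constant.

Each $x\in X$ has a neighbourhood $V$ that misses all unfinished tubes of large level and on which, off at most one core, $G'$ is defined and $d(G',g(x))\le1$. Indeed, if $x$ is interior to a finished tube, take the interior of the largest one. Otherwise $G'$ is continuous near $x$, and $G'(x)=g(x)$.

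Approximate the truncated factors tube by tube, using Proposition 5.2(a). Lemma 3.1 gives an almost embedding $e$ of the union of the sets $V$, with $d(e,G')\le1$. Then $e(V)$ lies within distance $2$ of $g(x)$, as required. ∎

## 6. Tubes of higher dimension

**Proposition 6.1.** *Let $j\ge2$, $m\ge2j+2$ and $n=m-j-1$. Let $T=\mathbb R^j\times D^{n+1}$, let $X\subset T$ have dimension at most $n$, and let $\mathcal W$ be an open cover of $T^*$.*

*There are a relatively open set $O\supset X\cup\partial T$ in $T$, a closed $(j-1)$-thin set $\Gamma\subset O$ missing $\partial T$, and an almost embedding $e:O\setminus\Gamma\dashrightarrow T^*$ equal to the identity on $\partial T$, such that every point of $O\setminus\Gamma$ has a neighbourhood whose image lies in a member of $\mathcal W$. If $j\ge3$, then $e$ is defined on all of $O\setminus\Gamma$.*

*Proof.* Using stereographic projection, regard $T$ as a subset of
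$$S^m=(S^j\times D^{n+1})\cup C,\qquad C=D^{j+1}\times S^n .$$
Put $P=S^j\times0$. We use the bi-Lipschitz equivalent PL model in which discs are cubes.

It suffices to construct $e$ with values in $S^m\setminus P$, equal to the identity on $C$. To see this, note that $S^j\times(0,1]$ is a punctured ball. An inversion shows that, after deleting $(\infty,1)$, it embeds smoothly in $\mathbb R^j\times(0,1]$ by a map fixing $\mathbb R^j\times1$. The product of this map with the identity of $S^n$ returns the image of $e$ to $T^*$. We pull $\mathcal W$ back accordingly.

By (F3), the projection $C\to S^n$ extends over $X\cup C$. By (F5), there are an open set $U\supset X\cup C$ in $S^m$ and a class $u\in H^n(U)$ such that $u|_C$ is Alexander dual to $P$.

Triangulate $U$ with $C$ as a full subcomplex, and put $Q=C\cup U^{(n+1)}$. The complementary complex $\Gamma$ of Lemma 2.1(a) has dimension at most $j-1$. By that lemma, it suffices to construct $e$ on a neighbourhood of $Q$.

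List the simplices of $Q$ not in $C$ as $\sigma_1,\sigma_2,\dots$, with faces first. If $j=2$ and $\dim\sigma_t=n+1$, choose a smaller concentric simplex $\sigma_t^\circ\subset\operatorname{int}\sigma_t$ and put $\sigma_t^-=\sigma_t\setminus\operatorname{int}\sigma_t^\circ$. In all other cases put $\sigma_t^-=\sigma_t$. Let
$$A_t=C\cup\sigma_1^-\cup\dots\cup\sigma_t^- .$$
Fix a subdivision in which all these sets are subcomplexes. Write $N(\cdot)$ for second derived neighbourhoods in it. We may assume that $N(C)$ misses $P$.

We construct PL homeomorphisms $H_t$ of $S^m$, with $H_0=\mathrm{id}$, such that:

- $H_t=H_{t-1}$ on $N(A_{t-1})$;
- $P_t=H_t^{-1}(P)$ misses $N(A_t)$, and its class in $H_j(S^m\setminus A_t)$ is dual to $u|_{A_t}$.

Put $Y=S^m\setminus A_{t-1}$ and $Y'=Y\setminus\sigma_t$. We claim that $Y'$ is simply connected. For $j\ge3$ this is general position, since $S^m\setminus C\simeq S^j$. For $j=2$, collapse each punctured simplex to its boundary. If $\dim\sigma_t=n+1$, then collapse $\sigma_t$ through a face outside $C$. This collapses $A_{t-1}\cup\sigma_t$ to the union of $C$ and a complex of codimension at least three, and general position applies again.

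The pair $(Y,Y')$ is $(j-1)$-connected, so $\pi_j(Y,Y')\cong H_j(Y,Y')$. Let $z\in H_j(Y')$ be dual to $u|_{A_{t-1}\cup\sigma_t}$. It maps to the homology class of $P_{t-1}$. Hence the homotopy class of $P_{t-1}$ vanishes in $\pi_j(Y,Y')$, and so comes from some $\alpha\in\pi_j(Y')$.

The difference between $z$ and the Hurewicz image of $\alpha$ comes from $H_{j+1}(Y,Y')$. This group is zero or is generated by a disc normal to $\sigma_t$. Adding a multiple of the boundary of that disc, we arrange that $\alpha$ represents $z$.

The same conclusions hold for complements of regular neighbourhoods. So represent $\alpha$ by an embedded sphere $P_t$ missing $N(A_{t-1}\cup\sigma_t)$. By (F6), $P_t$ is ambient isotopic to $P_{t-1}$ in the complement of $N(A_{t-1})$. This defines $H_t$.

The maps $H_t$ converge to a PL embedding $H$ of the open set $\bigcup\operatorname{int}N(A_t)$ into $S^m\setminus P$. For $j\ge3$ this open set contains $Q$, and we are done.

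For $j=2$ we make one further adjustment at each punctured simplex. Choose a product ball $B_t=D^{n+1}\times D^2$ in $\operatorname{int}N(\sigma_t^\circ)$, with
$$B_t\cap Q=D^{n+1}\times0,\qquad\sigma_t^\circ=\tfrac12D^{n+1}\times0.$$
When choosing $H_t$, precompose it with a PL homeomorphism supported in $N(\sigma_t^\circ)$ that shrinks $B_t$. In this way arrange that $H_t(B_t)$ lies in a member of $\mathcal W$. Neither inductive condition is affected.

Now shrink the factor $D^2$ so that the shell $(D^{n+1}\setminus\operatorname{int}\frac12D^{n+1})\times D^2$ lies in $\operatorname{int}N(A_t)$. Choose a neighbourhood of $Q$ that is contained in $\operatorname{dom}H\cup\bigcup B_t$ and misses each $D^{n+1}\times\partial D^2$.

On this neighbourhood let $e=H$ outside the balls $B_t$. In $B_t\setminus(0\times D^2)$, first push radially into the shell, fixing $\partial D^{n+1}\times D^2$, and then apply $H$. This is an almost embedding. Its exceptional set lies in the discs $0\times D^2$, and near each of them its image lies in $H_t(B_t)$. ∎

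## 7. Proofs of the theorems

**Proposition 7.1.** *Let $U\subset\mathbb R^m$ be open, let $\Sigma$ be thin and closed in $U$, and let $X\subset U$ have dimension at most $m-3$. Let $\mathcal W$ be an open cover of $U\setminus\Sigma$, and let $\varepsilon:X\to(0,\infty)$ be continuous.*

*There are an open $U'\supset X$ and an almost embedding $e:U'\dashrightarrow U\setminus\Sigma$ such that each $x\in X$ has a neighbourhood $V$ with $e(V)\subset W\cap B(x,\varepsilon(x))$ for some $W\in\mathcal W$.*

*Proof.* All maps, tubes and covers in this proof are chosen small. By Lemma 2.1 we may assume that $\Sigma$ is a finely triangulated $2$-polyhedron.

Proposition 5.3 gives a flexible map $g_1:X\to U\setminus\Sigma^{(1)}$ whose image $X_1$ has dimension at most $m-3$. Apply Proposition 6.1 to $X_1$ in tubes about the open $2$-simplices. This gives an open $O\supset X_1$, a closed $1$-thin set $\Gamma\subset O$, and an almost embedding
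$$e_3:O\setminus\Gamma\dashrightarrow U\setminus\Sigma .$$
It also gives an open cover $\mathcal W_2$ of $O\setminus\Gamma$ whose members are carried by $e_3$ into members of $\mathcal W$.

Proposition 5.3 gives a flexible map $g_2:X_1\to O\setminus\Gamma$. Flexibility of $g_2$ gives an almost embedding $e_2$ of a neighbourhood of $X_1$, and an open cover $\mathcal W_1$ of that neighbourhood whose members are carried into members of $\mathcal W_2$. Flexibility of $g_1$, applied to $\mathcal W_1$, gives an almost embedding $e_1$ of a neighbourhood of $X$.

Take $e=e_3e_2e_1$. Each $x\in X$ is joined to the corresponding set $e(V)$ by a chain of boundedly many small displacements and small sets. This gives the bound by $\varepsilon$. ∎

**Proposition 7.2.** *Let $j\ge2$ and $m\ge2j+2$. Let $U\subset\mathbb R^m$ be open, let $\Sigma$ be $j$-thin and closed in $U$, and let $X\subset U$ have dimension at most $m-j-1$. Then there are arbitrarily small embeddings $X\to U\setminus\Sigma$.*

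*Proof.* **The case $j=2$.** We construct open sets $U_i\supset X$, closed thin sets $\Sigma_i\subset U_i$, open embeddings $E_i:U_i\setminus\Sigma_i\to U\setminus\Sigma$, and continuous functions $\delta_i>0$ on $X$ with $B_i(x):=B(x,\delta_i(x))\subset U_i$. Start with $U_0=U$, $\Sigma_0=\Sigma$, $E_0=\mathrm{id}$, and $\delta_0$ below the prescribed control function.

At stage $i$, let $\mathcal W_i$ consist of the open sets $W$ that have compact closure in $U_i\setminus\Sigma_i$ and satisfy $\operatorname{diam}E_i(W)<2^{-i}$. Proposition 7.1, applied with $\mathcal W_i$ and $\delta_i/3$, gives an open embedding
$$e_i:U_{i+1}\setminus\Sigma_{i+1}\to U_i\setminus\Sigma_i .$$
Put $E_{i+1}=E_ie_i$. By a partition of unity, choose $\delta_{i+1}\le2^{-i}$ so that, for every $x$, the set $e_i(B_{i+1}(x))$ lies in $B(x,\delta_i(x)/2)$ and in a member of $\mathcal W_i$.

The sets $F_i(x)=E_i(B_i(x)\setminus\Sigma_i)$ are open and nonempty, and their diameters tend to zero. The closure of $F_{i+1}(x)$ is compact, and
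$$\overline{F_{i+1}(x)}\subset E_i\big(\overline B(x,\delta_i(x)/2)\setminus\Sigma_i\big)\subset F_i(x).\tag{4}$$
Let $f(x)$ be the unique point of $\bigcap_iF_i(x)$. It lies in $B_0(x)\setminus\Sigma$.

If $x'$ is close to $x$, then $\overline B(x',\delta_i(x')/2)\subset B_i(x)$. So $f(x')\in F_i(x)$ by (4), and $f$ is continuous.

Conversely, suppose that $f(x')$ lies in the neighbourhood $F_i(x)$ of $f(x)$. Since $E_i$ is injective, $B_i(x')$ meets $B_i(x)$. So $|x-x'|<2^{2-i}$ for $i\ge1$. Hence $f$ is an embedding.

**The case $j\ge3$.** We use induction on $j$. By Lemma 2.1, assume that $\Sigma$ is a finely triangulated polyhedron. By the case $j-1$, move $X$ off $\Sigma^{(j-1)}$. Apply Proposition 6.1 in small tubes about the $j$-simplices. It gives an open $O\supset X$, a closed $(j-1)$-thin set $\Gamma\subset O$, and a small embedding $e:O\setminus\Gamma\to U\setminus\Sigma$. Use the case $j-1$ again to move $X$ into $O\setminus\Gamma$, and apply $e$. ∎

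**Proof of Theorem 2.** Put $j=m-n-1$. Then $j\ge2$ and $m\ge2j+2$. Write $\Sigma$ as a union of compact sets $\Sigma_1,\Sigma_2,\dots$. Starting from the inclusion, use Proposition 7.2 repeatedly to obtain embeddings $f_i$ with $f_i(X)\cap\Sigma_i=\emptyset$.

After choosing $f_i$, use a partition of unity to choose a continuous $\eta_i>0$ on $X$ such that $\eta_i(x)<\operatorname{dist}(f_i(x),\Sigma_i)$ and
$$|f_i(x)-f_i(x')|<3\eta_i(x)\quad\Longrightarrow\quad|x-x'|<1/i .$$
Make the successive moves so small that the $f_i$ converge uniformly to a map $f$ with $|f-\mathrm{id}|<\varepsilon$ and $|f-f_i|\le\eta_i$ for all $i$.

Then $f$ misses $\Sigma$. If $|f(x)-f(x')|<\eta_i(x)$, then
$$|f_i(x)-f_i(x')|<3\max\{\eta_i(x),\eta_i(x')\},$$
so $|x-x'|<1/i$. Thus $f$ is an embedding. ∎

**Proof of Theorem 1.** If $m\ge2n+1$, the set $X$ has a metrizable compactification of dimension at most $n$, and this embeds in $N^m_n$ by the Menger–Nöbeling theorem [En, HW]. So assume $n+3\le m\le2n$, which forces $m\ge6$.

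The complement of $N^m_n$ is a union of $(m-n-1)$-planes $P_1,P_2,\dots$. Let $a_i:\mathbb R^m\setminus P_i\to\mathbb R^m$ move each point orthogonally away from $P_i$ by the distance $3^{-i}$. This map does not decrease distances. It has a $1$-Lipschitz left inverse $b_i:\mathbb R^m\to\mathbb R^m$, which moves each point $z$ towards $P_i$ by $\min\{3^{-i},\operatorname{dist}(z,P_i)\}$.

The set
$$\Sigma=\bigcup_i b_1\cdots b_{i-1}(P_i)$$
is $\sigma$-compact, and $\mathcal H^{m-n}(\Sigma)=0$. First embed $X$ in a ball, and then apply Theorem 2 with $\varepsilon=1$. We may thus assume that $X$ is bounded and misses $\Sigma$.

All the composites $a_i\cdots a_1$ are then defined on $X$. They converge uniformly to a bounded map $F$ that does not decrease distances, so $F$ is an embedding. For every $i$,
$$\operatorname{dist}(F(X),P_i)\ \ge\ 3^{-i}-\sum_{l>i}3^{-l}\ =\ \tfrac12\,3^{-i}.$$
Hence the closure of $F(X)$ is a compact subset of $N^m_n$. ∎
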